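\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{col}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Uniqueness for a Thin-Film Equation with Nonlinear Diffusion]{Uniqueness of Weak Solutions with Moving Free Boundaries for a Thin-Film Equation with Nonlinear Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
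\subjclass[2020]{35A02, 35K65, 35R35}
\keywords{Thin-film equation, porous-medium equation, uniqueness, contact line, Lyapunov functional}

\begin{abstract}
We prove that weak solutions of $u_t+(u^nu_{xxx}-u^{m-1}u_x)_x=0$ are unique for all time if $2\le n\le 20/7$ and $1<m\le 2(n+3)/9$. This range includes Navier slip. The initial datum may have any size and any zero set, provided that it lies in a scaling-subcritical Sobolev class. No structure is prescribed at the contact lines, which may wait, advance and collide. The proof combines a stability estimate in $H^{-1}$, a weighted energy estimate valid for every weak solution, and a second-order functional which is dissipated by each of the two operators. In the larger range $2\le n<3$, $1<m<1+n/5$, we obtain uniqueness for short times and regularity outside a closed null set of times.
\end{abstract}

\maketitle

\section{Introduction}

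Non-negative weak solutions of the thin-film equation
\begin{equation}\label{TFE}\tag{TFE}
u_t+(u^nu_{xxx})_x=0
\end{equation}
have been available since the work of Bernis and Friedman \cite{BF}, and much is known about how their supports spread. A more basic matter has remained unsettled. Beretta, Bertsch and Dal Passo \cite{BBD} showed that weak solutions are not unique in general, and asked whether a zero contact angle selects one of them. We study this problem for
\begin{equation}\label{TFPM}\tag{TFPM}
u_t+(u^nu_{xxx}-u^{m-1}u_x)_x=0 ,
\end{equation}
which Bertozzi and Pugh \cite{BP} proposed as a model for a spreading film subject to van der Waals forces with a cut-off. For $(n,m)\in[2,3)\times(1,2)$, Utley \cite{U} recently determined the rate at which the support of a zero-contact-angle solution grows. Those estimates hold for every solution with a given datum, but do not say whether there is more than one. We therefore ask:
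\begin{enumerate}
\item Does the initial datum determine the weak solution, and hence its free boundary, at least for a short time?
\item Does it do so for all time, without smallness assumptions and through changes in the topology of the support?
\item How regular is an arbitrary weak solution at positive times?
\end{enumerate}

We answer these questions in one space dimension, for explicit ranges of exponents. The two operators in \eqref{TFPM} balance when a film of height $h$ varies on the length scale $h^{(n-m+1)/2}$. If thin parts of the film vary more slowly than this, the porous-medium term governs the contact line and a stability estimate is available. The main task is to show that the fourth-order term cannot create steeper structures at arbitrarily small heights.

\subsection{Definitions and Statements of Main Results}

We work on a circle $\T$ of arbitrary length and on an arbitrary finite time interval $[0,T]$. The Cauchy problem on $\R$ is a special case (Remark \ref{rem-class}). Throughout, $\delta:=m-1$. We use two sets of exponents, the second contained in the first:
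\begin{gather}
2\le n<3,\qquad 1<m<1+\tfrac n5, \label{A1}\tag{A1}\\
2\le n\le\tfrac{20}{7},\qquad 1<m\le\tfrac29(n+3). \label{A2}\tag{A2}
\end{gather}
Under \eqref{A1} we have $\delta<(n-\delta)/4$. We fix an arbitrary number
\begin{equation}\label{sigma}
\sigma\in\Big(\delta,\frac{n-\delta}{4}\Big),\qquad\text{and set}\quad p:=2-2\sigma>0 .
\end{equation}
For uniqueness we will assume that the initial datum satisfies
\begin{equation}\label{A3}\tag{A3}
u_0\ge0,\qquad u_0^\sigma\in H^1(\T).
\end{equation}
The quantity $\|(u^{(n-\delta)/4})_x\|_{L^2}$ is invariant under the scaling of \eqref{TFPM}, so \eqref{A3} allows any subcritical exponent. For example, a droplet which is smooth where positive and behaves like $\mathrm{dist}^{\,\beta}$ at its contact points satisfies \eqref{A3} for some $\sigma$ as soon as $\beta>2/(n-m+1)$.

\begin{defn}\label{def-sol}
Let $0\le u_0\in H^1(\T)$. A non-negative function $u\in C([0,T]\times\T)\cap L^\infty(0,T;H^1(\T))$, smooth on $\{u>0,\ t>0\}$, is a \emph{weak solution} with datum $u_0$ if:
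\begin{enumerate}
\item $\cI\in L^1(0,T)$, where
\[
\cI(t):=\int_{\{u(t)>0\}} u^nu_{xxx}^2+u^{n-2}u_x^2u_{xx}^2+u^{n-4}u_x^6+u^\delta u_{xx}^2+u^{\delta-2}u_x^4 ;
\]
\item $u_t+J_x=0$ in distributions, where $J:=\mathbf 1_{\{u>0\}}(u^nu_{xxx}-u^\delta u_x)$;
\item $u(t)\to u_0$ in $H^1(\T)$ as $t\downarrow0$.
\end{enumerate}
\end{defn}

The term $u^{n-4}u_x^6$ in $\cI$ is what encodes the zero contact angle.

\begin{remark}\label{rem-class}
Let $u$ be a strongly energy dissipating solution on $\R$ in the sense of \cite[Definition 1.1]{U}. Its support is bounded on $[0,T]$ by \cite[Corollary 1.9]{U}, so we may regard it as a function on a large circle. It is then a weak solution. Indeed, use the energy estimate in that definition with a cut-off equal to one on the support. This gives (3), controls the last two terms of $\cI$, and controls $w_{xxx}^2+w_x^6/w^4$ for $w=u^{(n+2)/2}$. One integration by parts bounds $\int|w_{xx}|^3/w$ by the latter terms, and (1) follows. Continuity and interior smoothness follow as in \cite{BF}.
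\end{remark}

We measure regularity by
\[
\cE[u]:=\int_{\{u>0\}}u^{-p}u_x^2=\sigma^{-2}\|(u^\sigma)_x\|_{L^2}^2,\qquad
\cK[u]:=\operatorname*{ess\,sup}_{\{u>0\}}\,u^{n-4}u_x^4=\big(\tfrac4n\big)^4\|(u^{n/4})_x\|_{L^\infty}^4 .
\]

\begin{defn}
A weak solution is \emph{regular on} $[t_1,t_2]$ if
\[
\sup_{t_1\le t\le t_2}\cE[u(t)]+\int_{t_1}^{t_2}\cK[u(t)]\,dt<\infty .
\]
\end{defn}

The first theorem answers Question 1.

\begin{thm}\label{thm-local}
Assume \eqref{A1} and let $u$ be a weak solution.
\begin{enumerate}
\item If $u_0$ satisfies \eqref{A3}, then $u$ is regular on $[0,\tau]$ for some $\tau>0$.
\item If $u$ is regular on $[0,\tau]$, then every weak solution with the same datum equals $u$ on $[0,\tau]$.
\item For any datum, $u$ is regular near every time outside a closed null set.
\end{enumerate}
\end{thm}

Our main result answers Questions 2 and 3. For $w$ of mean zero, put $\|w\|_{-1}:=\min\{\|z\|_{L^2}:z_x=w\}$.

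\begin{thm}\label{thm-global}
Assume \eqref{A2}.
\begin{enumerate}
\item For every non-negative $u_0\in H^1(\T)$ there is a weak solution, and every weak solution is regular on $[\tau,T]$ for all $\tau\in(0,T)$.
\item If $u_0$ satisfies \eqref{A3}, then there is exactly one weak solution, and it is regular on $[0,T]$.
\item If $u_0$ and $v_0$ satisfy \eqref{A3} and have equal mass, then the corresponding solutions satisfy
\begin{equation}\label{stab}
\|u(t)-v(t)\|_{-1}\le\exp\Big(\Lambda\int_0^t\cK[u]+\cK[v]\Big)\,\|u_0-v_0\|_{-1},\qquad \Lambda=\Lambda(n).
\end{equation}
\end{enumerate}
\end{thm}

By Remark \ref{rem-class}, this applies directly to the Cauchy problem.

\begin{col}\label{col-cauchy}
Assume \eqref{A2}, and let $u_0\ge0$ have compact support with $u_0^\sigma\in H^1(\R)$. Any two strongly energy dissipating solutions with datum $u_0$ coincide on $[0,\infty)\times\R$. In particular, the free boundary and all waiting times are determined by $u_0$.
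\end{col}

\subsection{Discussion of Results}

The solutions in Corollary \ref{col-cauchy} do have moving free boundaries. Their support is compact at all times, and it reaches every point of $\R$ in finite time \cite[Corollary 1.9, Theorem 1.10]{U}. Separate droplets therefore meet, and uniqueness persists through these collisions.

Earlier uniqueness theorems with moving contact lines are mostly perturbative. They hold near a steady state, a travelling wave or a self-similar solution, in function spaces adapted to that profile. See \cite{GKO,John} for $n=1$, \cite{GGKO} for $n=2$, \cite{GW} for general mobilities, and \cite{GI} for a case of \eqref{TFPM} with $n=1$. De Nitti and Fischer \cite{DF} record that no uniqueness result was known for weak solutions with a free boundary, apart from Dirac data at $n=1$ \cite{MMT}.

The closest work is the recent paper of Taranets and Chugunova \cite{TC} on \eqref{TFE}. They prove uniqueness among solutions which are assumed to be monotone near each contact point, with $uu_{xx}/u_x^2$ confined to an admissible band. These assumptions exclude changes in the number of contact points. In Theorem \ref{thm-global}, the regularity needed for uniqueness is proved for every weak solution. We know of no published result of this kind for a thin-film equation with moving contact lines.

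The theorem also adds a local statement to the competition of the two operators described in \cite{U}. There, the fourth-order term sets the spreading rate for short times. However, finiteness of $\cK$ gives
\[
u(t,x)\lesssim \cK[u(t)]^{1/n}\,\mathrm{dist}\big(x,\{u(t)=0\}\big)^{4/n}\qquad\text{for almost every }t .
\]
This is the flatness at which a contact line of \eqref{TFE} waits \cite{DGG,DF}. The profile $\mathrm{dist}^{3/n}$ of an advancing thin-film front is thus excluded for almost every time, while the porous-medium profile $\mathrm{dist}^{1/(m-1)}$ is allowed.

For the same reason our method needs the second-order term, and it does not settle the question of \cite{BBD} for \eqref{TFE} itself. We also do not treat higher dimensions, the no-slip exponent $n=3$, or possible branching at $t=0$ from data violating \eqref{A3}. The restrictions in \eqref{A2} come from the functional of Section \ref{sec-second}, and we do not claim that they are sharp.

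Several ingredients are borrowed. The overall scheme of a local theory, a uniqueness criterion and a continuation argument is that of Leray \cite{Leray}. Estimates in $H^{-1}$ are classical for the porous-medium equation \cite{Vazquez}. Weighted energies $\int u^{-p}u_x^2$ for \eqref{TFE} were studied by Laugesen \cite{Laugesen}. In Section \ref{sec-second} we treat integration by parts as a problem about polynomials, following J\"ungel and Matthes \cite{JM}, but with different formulas on the convex and concave parts of the profile.

\subsection{Layout of the Paper \& Prerequisites}

\begin{itemize}
\item Section \ref{sec-energy} shows that finiteness of $\cE$ propagates for a short time along any weak solution and controls $\cK$.
\item Section \ref{sec-second} constructs a subcritical Lyapunov functional for positive solutions. This is where the exponents in \eqref{A2} originate.
\item Section \ref{sec-local} proves the stability estimate and Theorem \ref{thm-local}.
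\item Section \ref{sec-global} proves Theorem \ref{thm-global} and Corollary \ref{col-cauchy}.
\end{itemize}

Unless stated otherwise, $c>0$, $\Lambda$ and the constants in $\lesssim$ depend only on $n,m,\sigma$. Integrands containing derivatives of $u$ are taken to be zero on $\{u=0\}$.

We use two known facts. The first is Bernis' inequality \cite{Bernis}: for $\frac12<n<3$ and smooth positive $u$ on $\T$,
\begin{equation}\label{bernis}
\int u^{n-4}u_x^6+u^{n-1}|u_{xx}|^3\lesssim\int u^nu_{xxx}^2 .
\end{equation}
The second comes from standard parabolic theory, as used in \cite{BF}. A smooth positive datum has a smooth positive solution on a maximal time interval, and this solution can be continued as long as it stays bounded in $H^1$ and bounded away from zero.

Finally, fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The following lemma justifies integration by parts across zeros of $u$.

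\begin{lemma}\label{lem-zero}
Let $0\le u\in H^1(\T)$, and let $u$ and $g$ be smooth on $\{u>0\}$. If $g$, $g_x$ and $gu_x/u$ are integrable there, then the extension of $g$ by zero lies in $W^{1,1}(\T)$, with derivative $\mathbf 1_{\{u>0\}}g_x$.
\end{lemma}

\begin{proof}
Differentiate $g\chi(u/\rho)$, use $|\partial_x\chi(u/\rho)|\lesssim\mathbf 1_{\{\rho<u<2\rho\}}|u_x|/u$, and let $\rho\to0$.
\end{proof}

\section{Evolution of a Subcritical Energy}\label{sec-energy}

In this section we assume \eqref{A1}, and $u$ is any weak solution.

\begin{lemma}\label{lem-identity}
Let $\phi\in C^\infty([0,\infty))$ be positive and constant near $0$. Put $f(u):=u^\delta\phi(u)^{-1/2}$ and $\psi:=\phi(u)^{1/2}u_x$. For $0\le t_1<t_2\le T$,
\begin{equation}\label{identity}
\begin{split}
\int\phi(u)u_x^2\,\bigg|_{t_1}^{t_2}={}&-\int_{t_1}^{t_2}\!\!\int u^nu_{xxx}\big(2\phi u_{xxx}+4\phi'u_xu_{xx}+\phi''u_x^3\big)\\
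&-\int_{t_1}^{t_2}\!\!\int\Big(2u^\delta\psi_x^2-\tfrac23f''(u)\phi^{3/2}u_x^4\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi_\rho:=\phi\,\chi(\cdot/\rho)$ and $G_\rho:=2\phi_\rho(u) u_{xx}+\phi_\rho'(u)u_x^2$. These vanish near $\{u=0\}$, so for $t>0$
\[
\frac{d}{dt}\int\phi_\rho(u)u_x^2=-\int G_\rho u_t=-\int u^nu_{xxx}(G_\rho)_x-\int G_\rho(u^\delta u_x)_x .
\]
Integrate in time, using Definition \ref{def-sol}(3) if $t_1=0$. On the range of $u$, the quantity $|\phi_\rho|+|u\phi_\rho'|+|u^2\phi_\rho''|$ is bounded uniformly in $\rho$. Hence both integrands are dominated by a multiple of the integrand of $\cI$, and we may let $\rho\to0$.

The first integral gives the first line of \eqref{identity}. The second integrand becomes
\[
2\phi^{1/2}\psi_x\,(f(u)\psi)_x=2u^\delta\psi_x^2+\tfrac23f'(u)(\psi^3)_x .
\]
Integrating the last term by parts, by Lemma \ref{lem-zero}, gives the second line.
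\end{proof}

With $\phi=1$ we obtain the energy identity
\begin{equation}\label{energy}
\int u_x^2\,\bigg|_{t_1}^{t_2}+2\int_{t_1}^{t_2}\!\!\int\Big(u^nu_{xxx}^2+u^\delta u_{xx}^2+\tfrac{\delta(1-\delta)}3u^{\delta-2}u_x^4\Big)=0 .
\end{equation}
In particular $u\in C([0,T];H^1)$, so a weak solution can be restarted at any time.

Next we approximate the weight $u^{-p}$ while keeping $f$ concave. Since $\delta+p/2=1+\delta-\sigma<1$, the function $y(1-y)$ has a positive minimum $c_0$ on $[\delta,\delta+p/2]$. Choose a smooth function $\alpha$ with $0\le\alpha'\le c_0/2$, equal to $0$ on $(-\infty,0]$ and to $p/2$ near $+\infty$. Define $\phi_\eps$ by
\[
u\phi_\eps'/\phi_\eps=-2\alpha(\log(u/\eps)),\qquad \phi_\eps(u)=u^{-p}\ \text{ for large }u .
\]
Then $\phi_\eps$ is constant on $[0,\eps]$, is comparable to $(u+\eps)^{-p}$, and increases to $\phi_0:=u^{-p}$ as $\eps\downarrow0$. Moreover,
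\[
|u\phi_\eps'|+|u^2\phi_\eps''|\lesssim\phi_\eps\mathbf 1_{\{u>\eps\}},\qquad
\frac{u^2f''}{f}=(\delta+\alpha)(\delta+\alpha-1)+\alpha'\le-\frac{c_0}2 .
\]
For $\eps\ge0$ set
\[
\cE_\eps:=\int\phi_\eps u_x^2,\quad
\cD_\eps:=\int\phi_\eps\big(u^nu_{xxx}^2+u^\delta u_{xx}^2+u^{\delta-2}u_x^4\big),\quad
\cR_\eps:=\int_{\{u>\eps\}}\phi_\eps\big(u^{n-2}u_x^2u_{xx}^2+u^{n-4}u_x^6\big).
\]

\begin{lemma}\label{lem-weighted}
For $\eps>0$ and $0\le t_1<t_2\le T$,
\begin{equation}\label{weighted}
\cE_\eps(t_2)+c\int_{t_1}^{t_2}\cD_\eps\le\cE_\eps(t_1)+\Lambda\int_{t_1}^{t_2}\cR_\eps .
\end{equation}
For every $t>0$,
\begin{equation}\label{Kbound}
\cK[u]\lesssim\|u\|_{L^\infty}^{(n-\delta-4\sigma)/2}\,(\cD_0+\cR_0).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{identity} we have $-f''\phi_\eps^{3/2}\ge\frac{c_0}2\phi_\eps u^{\delta-2}$ and $\phi_\eps u_{xx}^2\lesssim\psi_x^2+\phi_\eps u^{-2}u_x^4$. Young's inequality applied to the terms containing $\phi_\eps'$ and $\phi_\eps''$ gives \eqref{weighted}.

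On each component of $\{u(t)>0\}$ the derivative $u_x$ vanishes somewhere. Therefore
\[
\cK[u]\le\int|(u^{n-4}u_x^4)_x|\lesssim\Big(\int u^{n-p-4}u_x^6\Big)^{1/2}\Big(\int u^{n+p-4}\big(u_{xx}^2+u^{-2}u_x^4\big)\Big)^{1/2}.
\]
Since $(n+p-4)-(\delta-p)=n-\delta-4\sigma>0$, this proves \eqref{Kbound}.
\end{proof}

To absorb $\cR_\eps$ we use a local interpolation inequality.

\begin{lemma}\label{lem-interp}
Let $I$ be an interval of length $\ell$, and let $w\in H^3(I)$ have oscillation at most $M$. Then
\[
\int_I\big(M^{-2}w_x^6+w_x^2w_{xx}^2\big)\lesssim M^2\int_Iw_{xxx}^2+\ell^{-2}\int_Iw_x^4 .
\]
\end{lemma}

\begin{proof}
By scaling and subtracting a constant, assume $\ell=M=1$ and $|w|\le1$. Put $a:=\|w_{xxx}\|_{L^2}$ and $b:=\|w_x\|_{L^4}$.

If $a\ge1$, the Gagliardo--Nirenberg inequalities give $\|w_x\|_{L^6}^6+\|w_{xx}\|_{L^3}^3\lesssim a^2+1\le2a^2$, and H\"older's inequality finishes the proof.

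If $a\le1$, then $\|w_x\|_{L^\infty}+\|w_{xx}\|_{L^\infty}\lesssim\min\{1,a+b\}$. The left-hand side is then $\lesssim(a+b)^4\lesssim a^2+b^4$.
\end{proof}

\begin{lemma}\label{lem-short}
If $t_0<T$ and $\cE[u(t_0)]<\infty$, then $u$ is regular on $[t_0,t_0+\tau]$ for some $\tau>0$.
\end{lemma}

\begin{proof}
Take $t_0=0$ and put $N:=\cE[u_0]+1$. Let $\eta\in(0,\frac12)$ be a small constant, fixed below. Consider a time $t>0$ at which $\cE_\eps(t)\le N$. Then
\[
|(u(x)+\eps)^\sigma-(u(y)+\eps)^\sigma|\lesssim\sqrt N\,|x-y|^{1/2}.
\]
Suppose that $h:=u(x)\in[\eps,h_0]$. Let $I_x$ be the interval centred at $x$ of length $\ell=\eta^{-1}h^{(n-\delta)/2}$. On $I_x$ the right-hand side above is at most $\sqrt{N/\eta}\,h^{(n-\delta)/4}$. As $\sigma<(n-\delta)/4$, we can choose $h_0=h_0(N,\eta,|\T|)>0$, independent of $\eps$, such that $\ell<|\T|$ and the oscillation of $u$ on $I_x$ is at most $\eta h$.

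Apply Lemma \ref{lem-interp} with $M=\eta h$ and multiply by $h^{n-2}\phi_\eps(h)$. Since $u$ is comparable to $h$ on $I_x$, we get
\[
\int_{I_x}\phi_\eps\big(u^{n-2}u_x^2u_{xx}^2+u^{n-4}u_x^6\big)\lesssim\eta^2\int_{I_x}\phi_\eps\big(u^nu_{xxx}^2+u^{\delta-2}u_x^4\big).
\]
The compact set $\{\eps\le u(t)\le h_0\}$ can be covered by finitely many of the $I_x$, with each point in at most two of them. On $\{u>h_0\}$ we have $\phi_\eps\le h_0^{-p}$. Hence
\[
\cR_\eps\lesssim\eta^2\cD_\eps+h_0^{-p}\cI .
\]
Fix $\eta$ so small that the first term can be absorbed in \eqref{weighted}. Then, with new constants,
\[
\cE_\eps(t)+c\int_0^t(\cD_\eps+\cR_\eps)\le\cE[u_0]+\Lambda h_0^{-p}\int_0^t\cI
\]
for as long as $\cE_\eps\le N$.

Choose $\tau$ with $\Lambda h_0^{-p}\int_0^\tau\cI\le\frac12$. Since $\cE_\eps$ is continuous in time, the last estimate holds on $[0,\tau]$ for every $\eps>0$. Let $\eps\downarrow0$ and apply \eqref{Kbound}.
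\end{proof}

The hypothesis of Lemma \ref{lem-short} holds at almost every time, whatever the datum.

\begin{lemma}\label{lem-ae}
We have $\int_0^T\cE[u(t)]\,dt<\infty$.
\end{lemma}

\begin{proof}
Since $J\in L^2$, we may test the equation with $(u+\rho)^{\delta-1}$. Put $g(u):=u^n(u+\rho)^{\delta-2}$. Lemma \ref{lem-zero} gives
\[
\frac1{\delta(1-\delta)}\frac d{dt}\int_\T(u+\rho)^\delta=\int(u+\rho)^{\delta-2}u^\delta u_x^2+\int\big(gu_{xx}^2+g'u_x^2u_{xx}\big).
\]
We have $|g|+|ug'|\lesssim\|u\|_{L^\infty}^{n-2}u^\delta$, so the last integral is bounded by a multiple of $\cI$, uniformly in $\rho$. Integrating in time and letting $\rho\to0$ gives $\int_0^T\!\int u^{2\delta-2}u_x^2<\infty$. The claim follows because $\sigma>\delta$ and $u$ is bounded.
\end{proof}

\section{A Second-Order Lyapunov Functional}\label{sec-second}

In this section we assume \eqref{A2}, and $u$ is smooth and positive. For $s\in[0,1]$ put
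\[
\omega:=\frac s{10},\qquad \nu:=\frac1{20}+\frac{2s}5,\qquad \gamma:=1+\nu .
\]
The ratio $(3-\omega)/\gamma$ decreases from $20/7$ to $2$ as $s$ runs through $[0,1]$. We fix $s$ by requiring $n\gamma=3-\omega$. Since $\delta\le(2n-3)/9$ and $13\omega<3\nu$,
\begin{equation}\label{subcrit}
r:=\gamma\delta\le\frac{3-2\omega-3\nu}9<\frac{1-5\omega}3\le\frac13 .
\end{equation}
The functional is
\begin{equation}\label{F}
\cF[u]:=\int P^\omega\big(P^2P_{xx}^2+P_x^4\big),\qquad P:=u^{1/\gamma}.
\end{equation}

To compute its derivative, write
\[
A:=P_x,\quad B:=PP_{xx},\quad C:=P^2P_{xxx},\quad E:=P^3P_{xxxx},\quad D:=P\partial_x .
\]
Then $DA=B$, $DB=C+AB$ and $DC=E+2AC$. With $\vartheta:=\gamma-\omega$ we have
\[
u^nu_{xxx}=\gamma P^\vartheta\big(C+3\nu AB-\nu(1-\nu)A^3\big).
\]
Hence \eqref{TFPM} becomes
\[
P_t=-P^{-\omega}\cL_1+P^{r-1}\big(B+(\nu+r)A^2\big),
\]
while the first variation of $\cF$ with respect to $P$ is $2P^{\omega-1}\cL_2$. Here
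\[
\cL_1:=E+p_1AC+p_2B^2+p_3A^2B-p_4A^4,\qquad \cL_2:=E+q_1AC+q_2B^2+q_3A^2B-q_4A^4,
\]
with
\begin{align*}
p_1&=2+3\nu+\vartheta,& p_2&=3\nu,& p_3&=3\nu(\nu+\vartheta),& p_4&=\vartheta\nu(1-\nu),\\
q_1&=4+2\omega,& q_2&=3+\tfrac32\omega,& q_3&=-4+3\omega+\omega^2,& q_4&=\tfrac32\omega .
\end{align*}
Along a solution we therefore have
\begin{equation}\label{Fdot}
\frac12\frac d{dt}\cF=-\int P^{-1}\cL_1\cL_2+\int P^{\omega+r-2}\big(B+(\nu+r)A^2\big)\cL_2 .
\end{equation}
We treat the two terms separately.

\begin{lemma}\label{lem-fourth}
For every smooth positive function $P$ on $\T$, we have $\int P^{-1}\cL_1\cL_2\ge0$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a normal form.} For every polynomial $H$ in $A,B,C$ we have $\int P^{-1}DH=0$. Write $\equiv$ for equality up to such a term $DH$. The choices $H=A^3B^2$, $AB^3$, $B^2C$, $A^2BC$ give
\begin{equation}\label{rulesB}
\begin{aligned}
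A^3BC&\equiv-\tfrac32A^2B^3-A^4B^2, & B^2E&\equiv-2BC^2+\tfrac43B^4+4A^2B^3,\\
AB^2C&\equiv-\tfrac13B^4-A^2B^3, & A^2BE&\equiv-A^2C^2+\tfrac23B^4+\tfrac{13}2A^2B^3+3A^4B^2 .
\end{aligned}
\end{equation}
The choices $H=AC^2$, $A^7$, $A^5B$, $A^4C$ then give
\begin{equation}\label{rulesG}
ACE\equiv-2A^2C^2-\tfrac12BC^2,\quad A^6B\equiv0,\quad A^5C\equiv-5A^4B^2,\quad A^4E\equiv6A^2B^3+14A^4B^2 .
\end{equation}
For $a\in\R^5$ let
\[
\mathcal N(a):=E^2+a_1A^2C^2+a_2BC^2+a_3B^4+a_4A^2B^3+a_5A^4B^2 .
\]
Expanding the product and applying these rules, we find $\cL_1\cL_2\equiv\mathcal N(a)+p_4q_4A^8$, where
\begin{align*}
a_1&=p_1q_1-2(p_1+q_1)-(p_3+q_3),\\
a_2&=-\tfrac12(p_1+q_1)-2(p_2+q_2),\\
a_3&=p_2q_2+\tfrac43(p_2+q_2)+\tfrac23(p_3+q_3)-\tfrac13(p_1q_2+p_2q_1),\\
a_4&=p_2q_3+p_3q_2+4(p_2+q_2)+\tfrac{13}2(p_3+q_3)-(p_1q_2+p_2q_1)-\tfrac32(p_1q_3+p_3q_1)-6(p_4+q_4),\\
a_5&=p_3q_3+3(p_3+q_3)-(p_1q_3+p_3q_1)-p_4(14-5q_1+q_2)-q_4(14-5p_1+p_2).
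\end{align*}
Since $p_4q_4\ge0$, it suffices to show that $\int P^{-1}\mathcal N(a)\ge0$.

\emph{Step 2: reduction to three coefficient vectors.} In terms of $s$, and with exact decimals,
\begin{align*}
a_1&=2.235+1.515s-0.55s^2,\qquad a_2=-9.9-3.55s,\qquad 3a_3=-3.92+9.9075s+1.775s^2,\\
a_4&=-4.72175+2.05425s+2.32475s^2+0.1515s^3,\\
a_5&=0.124625+0.32814375s-3.4094375s^2-0.11175s^3-0.0324s^4 .
\end{align*}
Any polynomial $g=\sum_{i=0}^4g_is^i$ can be written as
\[
g(s)=(1-s)^2g(0)+2s(1-s)\Big[g_0+\tfrac12g_1-\tfrac12g_3s-\tfrac12g_4(s+s^2)\Big]+s^2g(1).
\]
Thus $a$ is a convex combination of three vectors, which obey the following bounds.
\[
\begin{array}{c|ccccc}
 & a_1\ge & a_2= & a_3\ge & a_4\in & a_5\ge\\ \hline
\mathrm{I} & 2.23 & -9.9 & -1.31 & [-4.73,-4.72] & 0.12\\
\mathrm{II} & 2.99 & -11.675 & 0.34 & [-3.78,-3.69] & 0.28\\
\mathrm{III} & 3.2 & -13.45 & 2.58 & [-0.20,-0.19] & -3.11
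\end{array}
\]
It is enough to treat each row separately. We replace $a_1,a_3,a_5$ by their lower bounds. We replace $a_4$ by its lower bound on $\{B>0\}$ and by its upper bound on $\{B<0\}$. This decreases $\mathcal N$ pointwise.

\emph{Step 3: sums of squares.} Let $b_1,b_2,b_3,k,l$ be real numbers. By \eqref{rulesB} and the first rule in \eqref{rulesG},
\begin{equation}\label{sos}
\begin{split}
\mathcal N(a)+b_1D(AC^2)+DH={}&(E+b_1AC+b_2B^2+b_3A^2B)^2+\lambda_1A^2(C+kAB)^2\\
&+\lambda_2B(C+lAB)^2+\lambda_3B^4+\lambda_4A^2B^3+\lambda_5A^4B^2 .
\end{split}
\end{equation}
Here $H$ is a linear combination of $A^3B^2$, $AB^3$, $B^2C$, $A^2BC$, and
\begin{align*}
\lambda_1&=a_1+4b_1-b_1^2+2b_3,\\
\lambda_2&=a_2+b_1+4b_2,\\
\lambda_3&=a_3-b_2^2-\tfrac23b_2(4-b_1)-\tfrac43b_3+\tfrac23l\lambda_2,\\
\lambda_4&=a_4-2b_2(b_3+4-b_1)-b_3(13-3b_1)+3k\lambda_1-l(l-2)\lambda_2,\\
\lambda_5&=a_5-b_3(b_3+6-2b_1)-k(k-2)\lambda_1 .
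\end{align*}
The polynomial $H$ is divisible by $B$. Hence $P^{-1}DH=H_x$ integrates to zero over $\{B>0\}$ and over $\{B<0\}$ separately. Almost everywhere on $\{B=0\}$ we have $C=E=0$, so that set contributes nothing. We may therefore choose $b_2,b_3,k,l$ differently on the two sets, as long as $b_1$ is the same on both.

Our choices are listed below. The values of $\lambda_3,\lambda_4,\lambda_5$ are rounded towards zero.
\[
\begin{array}{cc|ccccc|ccccc}
 & & b_1 & b_2 & b_3 & k & l & \lambda_1 & \lambda_2 & \lambda_3 & \lambda_4 & \lambda_5\\ \hline
\mathrm{I} & B>0 & 4.4 & 2.7 & 1.3 & 2.25 & 2.75 & 3.07 & 5.3 & 0.10 & 0.46 & 0.34\\
\mathrm{I} & B<0 & 4.4 & 0 & 0 & 0 & -0.36 & 0.47 & -5.5 & 0.01 & -0.04 & 0.12\\
\mathrm{II} & B>0 & 4.4 & 3 & 1.3 & 2.25 & 3.1 & 3.83 & 4.725 & 0.17 & 0.82 & 0.07\\
\mathrm{II} & B<0 & 4.4 & 0 & 0 & 0 & 0 & 1.23 & -7.275 & 0.34 & -3.69 & 0.28\\
\mathrm{III} & B>0 & 5 & 3 & 2 & 2 & 3 & 2.2 & 3.55 & 0.01 & 0.35 & 0.89\\
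\mathrm{III} & B<0 & 5 & 0.4 & 1.4 & -0.2 & 0.15 & 1 & -6.85 & 0.13 & -0.21 & 0.09
\end{array}
\]
In every line, $\lambda_1,\lambda_3,\lambda_5$ are positive, while $\lambda_2$ and $\lambda_4$ have the sign of $B$. Every term on the right of \eqref{sos} is therefore non-negative. Multiply by $P^{-1}$, integrate over the two sets, and add.
\end{proof}

\begin{lemma}\label{lem-pme}
For every smooth positive function $P$ on $\T$, the second integral in \eqref{Fdot} is non-positive.
\end{lemma}

\begin{proof}
Put $\kappa:=\omega+r\in(0,1)$ and $\mu:=\nu+r>0$. Now let $\equiv$ denote equality of integrals against $P^{\kappa-2}$. Integrating $(P^{\kappa-1}H)_x$ for $H=BC$, $A^2C$, $AB^2$, $A^3B$, $A^5$ gives
\begin{gather*}
BE\equiv-C^2-(2+\kappa)ABC,\qquad A^2E\equiv-2ABC-(1+\kappa)A^3C,\\
B^3\equiv-2ABC-(1+\kappa)A^2B^2,\qquad A^3C\equiv-3A^2B^2-\kappa A^4B,\qquad A^4B\equiv\tfrac{1-\kappa}5A^6 .
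\end{gather*}
Consequently,
\[
-(B+\mu A^2)\cL_2\equiv C^2+2d_1ABC+d_2A^2B^2+d_3A^6,
\]
where
\begin{align*}
d_1&=2+\omega+\nu+\tfrac32r,\\
d_2&=-q_3+q_2(1+\omega-\nu)+3\mu(3+\omega-r),\\
d_3&=\tfrac{1-\kappa}5\big(q_4-\mu q_3+\mu\kappa(3+\omega-r)\big)+\mu q_4\ge0 .
\end{align*}
We have $0\le\omega\le0.1$, $0<\nu\le0.45$, $r<\frac13$ and $-q_3\ge3.5$. Therefore
\begin{align*}
d_2-d_1^2&\ge3.5+3(1-\nu)+3(\nu+r)(3-r)-(2.1+\nu+1.5r)^2\\
&=2.09+\nu(1.8-\nu)+r(2.7-6\nu)-5.25r^2>0 .
\end{align*}
The quadratic form in $(C,AB)$ is thus non-negative.
\end{proof}

We collect what will be needed about $\cF$. Let
\[
\theta:=\frac{4+\omega}{2\gamma},\qquad \beta:=\frac{1-5\omega}{3\gamma}-\delta .
\]
Then $\beta>0$ by \eqref{subcrit}. Also $2\theta-2\ge\frac{4}{1.45}-2>\frac13>\delta$.

\begin{lemma}\label{lem-F}
The functional $\cF$ is non-increasing along smooth positive solutions of \eqref{TFPM}. Every smooth positive $u$ satisfies
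\begin{equation}\label{Fprops}
\cF[u]\lesssim\|(u^\theta)_{xx}\|_{L^2}^2,\qquad u^{n-\delta-2}u_x^2\lesssim\cF[u]^{2/3}u^\beta .
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity follows from \eqref{Fdot} and Lemmas \ref{lem-fourth} and \ref{lem-pme}.

For $U:=u^\theta=P^{2+\omega/2}$ we have $\cF\lesssim\int U_{xx}^2+U_x^4/U^2$. The identity $\int U_x^4/U^2=3\int U_x^2U_{xx}/U$ shows that $\int U_x^4/U^2\le9\int U_{xx}^2$. This proves the first inequality.

Since $P_x$ vanishes somewhere,
\[
P^{1+\omega}|P_x|^3\le\int|(P^{1+\omega}P_x^3)_x|\lesssim\int P^\omega\big(A^4+A^2|B|\big)\lesssim\cF .
\]
In terms of $u$, this says $|u_x|\lesssim\cF^{1/3}u^{1-2\theta/3}$. The second inequality follows because $n-\delta-4\theta/3=\beta$.
\end{proof}

\section{Proofs of the Main Results: Uniqueness for Short Times}\label{sec-local}

In this section we assume \eqref{A1}.

\begin{lemma}\label{lem-stab}
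Let $u$ and $v$ be weak solutions of equal mass with $\cK[u],\cK[v]\in L^1(0,\tau)$. Then \eqref{stab} holds for $0\le t\le\tau$.
\end{lemma}

\begin{proof}
Let $w:=u-v$, and let $z_0$ be the primitive of $w(0)$ of least $L^2$-norm. Define
\[
z(t):=z_0-\int_0^t(J_u-J_v),
\]
where $J_u,J_v$ are the two fluxes. Then $z\in H^1(0,\tau;L^2)$ and $z_x=w$.

For almost every $t$, Lemma \ref{lem-zero} gives the distributional identity
\[
J_u=(u^nu_x)_{xx}-\tfrac{3n}2(u^{n-1}u_x^2)_x+\tfrac{n(n-1)}2u^{n-2}u_x^3-\tfrac1m(u^m)_x ,
\]
and likewise for $v$. The porous-medium terms contribute $-\frac1m\int w(u^m-v^m)\le0$ to the derivative of $\frac12\int z^2$. Hence
\begin{equation}\label{zdot}
\begin{split}
\frac12\frac d{dt}\int z^2\le{}&-\int w_x(u^nu_x-v^nv_x)-\frac{3n}2\int w(u^{n-1}u_x^2-v^{n-1}v_x^2)\\
&-\frac{n(n-1)}2\int z(u^{n-2}u_x^3-v^{n-2}v_x^3).
\end{split}
\end{equation}

Let $S:=\max\{u,v\}$ and $\kappa:=(\cK[u]+\cK[v])^{1/4}$. As $n<4$, we have $|u_x|+|v_x|\lesssim\kappa S^{1-n/4}$. We also have $|u^j-v^j|\lesssim S^{j-1}|w|$ for $j=n,n-1,n-2$. Therefore
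\begin{align*}
|u^nu_x-v^nv_x-S^nw_x|&\lesssim\kappa S^{3n/4}|w|,\\
|u^{n-1}u_x^2-v^{n-1}v_x^2|&\lesssim\kappa S^{3n/4}|w_x|+\kappa^2S^{n/2}|w|,\\
|u^{n-2}u_x^3-v^{n-2}v_x^3|&\lesssim\kappa^2S^{n/2}|w_x|+\kappa^3S^{n/4}|w| .
\end{align*}
Set $X:=\|S^{n/2}w_x\|_{L^2}$, $Y:=\|S^{n/4}w\|_{L^2}$ and $Z:=\|z\|_{L^2}$. Then \eqref{zdot} yields
\begin{equation}\label{XYZ}
\frac12\frac d{dt}Z^2+X^2\le\Lambda\big(\kappa XY+\kappa^2Y^2+\kappa^2XZ+\kappa^3YZ\big).
\end{equation}

To control $Y$, use $w=z_x$ and $|(S^{n/2})_x|\lesssim\kappa S^{n/4}$:
\[
Y^2=-\int S^{n/2}w_xz-\int(S^{n/2})_xwz\lesssim XZ+\kappa YZ .
\]
Thus $Y^2\lesssim XZ+\kappa^2Z^2$. By Young's inequality, the right-hand side of \eqref{XYZ} is at most $X^2+\Lambda\kappa^4Z^2$, with a larger $\Lambda=\Lambda(n)$. Gr\"onwall's lemma and $\|w(t)\|_{-1}\le Z(t)$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
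Part (1) is Lemma \ref{lem-short}.

For (2), let $v$ be a weak solution with the same datum. Let $t_*\le\tau$ be the largest time such that $u=v$ on $[0,t_*]$, and suppose that $t_*<\tau$. Then $\cE[v(t_*)]=\cE[u(t_*)]<\infty$. By Lemma \ref{lem-short}, $v$ is regular on an interval starting at $t_*$. Lemma \ref{lem-stab} shows that $u=v$ slightly beyond $t_*$, a contradiction.

For (3), let $O\subset(0,T)$ be the open set of times near which $u$ is regular. By Lemmas \ref{lem-ae} and \ref{lem-short}, almost every time either lies in $O$ or is the left endpoint of a component of $O$. There are only countably many such endpoints.
\end{proof}

\section{Proofs of the Main Results: Uniqueness for All Times}\label{sec-global}

In this section we assume \eqref{A2}. We first derive bounds for positive solutions which do not depend on the minimum of the datum.

\begin{lemma}\label{lem-positive}
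Let $v_0$ be smooth and positive, with $\|v_0\|_{H^1}+\cE[v_0]+\cF[v_0]\le N$. Then the smooth positive solution $v$ exists for all time, and
\begin{equation}\label{uniform}
\sup_{t\ge0}\big(\|v(t)\|_{H^1}+\cE[v(t)]\big)+\int_0^\infty\cK[v(t)]\,dt\le N',
\end{equation}
where $N'$ depends only on $N,n,m,\sigma$ and $|\T|$.
\end{lemma}

\begin{proof}
We argue on the maximal interval of existence. Conservation of mass and \eqref{energy} bound $\|v\|_{H^1}$, and hence $\|v\|_{L^\infty}$. They also bound the time integral of
\[
\mathcal G:=\int v^\delta v_{xx}^2+v^{\delta-2}v_x^4 .
\]
By Lemma \ref{lem-F}, the function $Q:=v^{n-\delta-2}v_x^2$ satisfies $Q\lesssim N^{2/3}v^\beta$, with $\beta>0$.

Because $v$ is positive, \eqref{weighted} holds with $\eps=0$. Its error term is
\[
\cR_0=\int Q\,v^{-p}\big(v^\delta v_{xx}^2+v^{\delta-2}v_x^4\big).
\]
Choose $h_0=h_0(N)>0$ such that $\Lambda Q\le c/2$ on $\{v\le h_0\}$, with $c$ and $\Lambda$ from \eqref{weighted}. On $\{v>h_0\}$ the factor $Qv^{-p}$ is bounded by a constant $N_1$, which has the same dependencies as $N'$. Thus
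\[
\cR_0\le\frac c{2\Lambda}\cD_0+N_1\mathcal G .
\]
Now \eqref{weighted} bounds $\cE[v]$ and the time integrals of $\cD_0$ and $\cR_0$. Together with \eqref{Kbound}, this proves \eqref{uniform} on the interval of existence.

It remains to show that $v$ stays positive. Integration by parts and Young's inequality give
\[
\frac16\frac d{dt}\int v^{-2}=-\int v^{n-4}v_{xx}^2+(4-n)\int v^{n-5}v_x^2v_{xx}-\int v^{\delta-4}v_x^2\le\int v^{n-6}v_x^4\le\cK[v]\int v^{-2}.
\]
Hence $\int v^{-2}$ stays bounded. If $v(t)$ has its minimum $h$ at $x_0$, then $v(t,x)\le h+N'|x-x_0|^{1/2}$. So $\int v^{-2}$ is at least a positive multiple of $\log(1/h)$ when $h$ is small. It follows that $v$ is bounded away from zero, and the solution is global.
\end{proof}

Stability transfers these bounds to arbitrary weak solutions.

\begin{lemma}\label{lem-continue}
Let $u$ be a weak solution and let $t_0<T$ satisfy $\cE[u(t_0)]<\infty$. Then $u$ is regular on $[t_0,T]$.
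\end{lemma}

\begin{proof}
We may assume that $u$ has positive mass. Let $t_*$ be the supremum of the times $t\le T$ such that $u$ is regular on $[t_0,t]$. By Lemma \ref{lem-short}, $t_*>t_0$. Choose $t_1\in(t_0,t_*)$ with $\cI(t_1)<\infty$, and put $U:=u(t_1)^\theta$.

\emph{Step 1: approximation at time $t_1$.} Since $2\theta-2>\delta$, the functions $u^{\theta-1}u_{xx}$ and $u^{\theta-2}u_x^2$ are square integrable at time $t_1$. Lemma \ref{lem-zero} then gives $U\in H^2(\T)$.

We have
\[
\cE[u(t_1)]=\theta^{-2}\int U^{2\sigma/\theta-2}U_x^2<\infty .
\]
The exponent of $U$ is negative, so this integral does not increase when $U$ is replaced by $U+1/j$. Mollify $U+1/j$ on a sufficiently small scale, take the power $1/\theta$, and multiply by a constant tending to one. This produces smooth positive functions $v_0^j$ which have the mass of $u$ and converge uniformly to $u(t_1)$.

By construction and by \eqref{Fprops}, both $\cE[v_0^j]$ and $\cF[v_0^j]$ are bounded independently of $j$. So is $\|v_0^j\|_{H^1}$, because $\int(v^j_0)_x^2\le\|v^j_0\|_{L^\infty}^p\cE[v^j_0]$.

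\emph{Step 2: passage to the limit.} Let $v^j$ be the solutions from Lemma \ref{lem-positive}, started at time $t_1$. They satisfy \eqref{uniform} with a common constant $N'$. For $t\in(t_1,t_*)$ we have $\cK[u]\in L^1(t_1,t)$, so Lemma \ref{lem-stab} gives $\|v^j(t)-u(t)\|_{-1}\to0$. The $H^1$-bound upgrades this to uniform convergence.

Both $\cE$ and $\cK$ are lower semicontinuous under uniform convergence. With Fatou's lemma we obtain
\[
\sup_{t_1\le t<t_*}\cE[u(t)]\le N',\qquad\int_{t_1}^{t_*}\cK[u(t)]\,dt\le N' .
\]
Continuity of $u$ gives $\cE[u(t_*)]\le N'$ as well. Thus $u$ is regular on $[t_0,t_*]$. If $t_*<T$, then Lemma \ref{lem-short} extends regularity beyond $t_*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
We begin with existence, following \cite{BF}. Let $u_0^j$ be smooth and positive with $u_0^j\to u_0$ in $H^1$. By Lemma \ref{lem-positive}, the corresponding solutions $u^j$ are global and positive.

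By \eqref{energy}, \eqref{bernis} and H\"older's inequality, the $u^j$ are bounded in $L^\infty(0,T;H^1)$, and their dissipations $\cI$ are bounded in $L^1(0,T)$. Their fluxes are therefore bounded in $L^2$, and the $u^j$ are uniformly H\"older continuous. A subsequence converges uniformly to some $u\ge0$. By interior parabolic estimates, the convergence is locally smooth on $\{u>0,\ t>0\}$.

On $\{u^j\le\rho\}$ the $L^2$-norm of the flux is $O(\rho^{n/2}+\rho^\delta)$, uniformly in $j$. Hence the fluxes converge weakly to $J$, which gives Definition \ref{def-sol}(2). Fatou's lemma gives (1). Finally, $\|u_x(t)\|_{L^2}\le\|(u_0)_x\|_{L^2}$ and the continuity of $u$ give (3).

Now let $u$ be any weak solution. By Lemma \ref{lem-ae}, there are arbitrarily small $t_0>0$ with $\cE[u(t_0)]<\infty$. Lemma \ref{lem-continue} then completes the proof of part (1).

Under \eqref{A3} we may take $t_0=0$, so every weak solution is regular on $[0,T]$. Lemma \ref{lem-stab} now gives \eqref{stab}, and with it uniqueness. This proves parts (2) and (3).
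\end{proof}

\begin{proof}[Proof of Corollary \ref{col-cauchy}]
Fix $T>0$. By Remark \ref{rem-class}, the two solutions are weak solutions on $[0,T]$ on a common large circle. They have the same datum, which satisfies \eqref{A3}. They coincide by Theorem \ref{thm-global}, and $T$ was arbitrary.
\end{proof}

\end{document}
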